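\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inddiff}{inddiff}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\G}{\Gamma}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rp}{\mathcal R^+}
\newcommand{\Mp}{\mathcal M^+}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{conjecture}[proposition]{Conjecture}
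\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\begin{document}

\title[$L^2$-rho classes and positive scalar curvature]{$L^2$-rho classes and the higher homotopy of spaces of positive scalar curvature metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed spin manifold of dimension $n\geq 6$ with fundamental group $\G$, and let $\Rp(M)$ be its space of positive scalar curvature metrics. We prove that, for every $k\geq 1$ and every base point, the index difference on $\pi_k(\Rp(M))$ rationally attains the image of the Baum--Connes assembly map up to homological degree $n+k-7$, including the part contributed by the torsion of $\G$. If $\G$ has torsion, the $L^2$-rho classes of positive degrees $k\equiv 3-n \bmod 4$ are algebraically independent, and they detect elements of infinite order in the homotopy groups of the observer moduli space. No further assumption on $\G$ and no upper bound on $k$ are needed.
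\end{abstract}

\maketitle

\setlength{\parskip}{\smallskipamount}

\section{Introduction}

Rho invariants of the spin Dirac operator link the torsion of the fundamental group $\G$ of a closed spin manifold $M^n$ to the space $\Rp(M)$ of its positive scalar curvature (psc) metrics. For the set of path components this link is well developed. Botvinnik and Gilkey treated finite groups \cite{BG}. Piazza and Schick showed that the Cheeger--Gromov invariant takes infinitely many values on $\Rp(M)\neq\emptyset$ whenever $\G$ has torsion and $n=4j+3\geq 7$ \cite{PS2}. After \cite{WY,BZ}, Xie, Yu and Zeidler proved that the relative indices of pairs of psc metrics rationally fill the image of the Baum--Connes assembly map up to homological degree $n-3$ \cite{XYZ}.

Azzali introduced the $L^2$-rho form in order to carry this method over to families \cite{Az}. She proved that its class is a concordance invariant of vertical psc metrics, and conjectured that it vanishes for torsion-free groups satisfying the maximal Baum--Connes conjecture. The complementary question is whether, in the presence of torsion, rho classes of \emph{positive degree} see anything of the topology of $\Rp(M)$.

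The higher homotopy groups of $\Rp(M)$ are usually studied through the index difference
\[
\inddiff\colon \pi_k(\Rp(M),g_0)\longrightarrow KO_{n+k+1}(C^*\G),
\]
see \cite{Hi,HSS,BERW}. The strongest results involving the fundamental group are due to Ebert and Randal-Williams \cite{ERW1,ERW2}. They prove rational surjectivity for $k$ large, if $\G$ is \emph{torsion-free}, has finite rational homological dimension and satisfies the Baum--Connes conjecture. They also point out in \cite[\S1.1]{ERW1} that their method only yields classes which die in the analytic structure group. Such classes are invisible to rho invariants. To our knowledge, no element of $\pi_k(\Rp(M))$, $k\geq1$, with a nontrivial rho invariant has been constructed so far.

Our main result, Theorem \ref{main}, says that for every $n\geq 6$, $k\geq1$, $g_0$ and $\G$, the span of the image of $\inddiff$ contains the image of the Baum--Connes assembly map up to homological degree $n+k-7$. Thus the surjectivity theorem of Ebert and Randal-Williams holds, for large $k$, without torsion-freeness. For finite groups it holds for all $k\geq 1$ (Corollary \ref{surj}).

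Next we turn to the $L^2$-rho classes $\rho_k\in H^k(\Rp(M);\R)$. We prove that a single nontrivial torsion element in $\G$ makes all the classes $\rho_k$ with $k\geq 1$ and $n+k\equiv 3\bmod 4$ algebraically independent on every component (Theorem \ref{rho}). This uses no form of the Baum--Connes conjecture. The new homotopy classes survive in the observer moduli space. For suitable $M$, the image of $\pi_k(\Rp(M))$ there has infinite rank for every $k\geq1$ (Proposition \ref{moduli} and Example \ref{thompson}).

As in \cite{BG}, the examples come from bundles of lens spaces. Over a base of high dimension these bundles are far from being families of metrics on a fixed manifold parametrised by a sphere. We convert them into such families inside the psc cobordism category of \cite{ERW2}, whose structure theorems are our main tool and are recalled in the appendix. Two new ingredients are required. First, we assign a closed psc manifold to each cycle in the classifying space of this category. This is a geometric counterpart of the delooped index difference of \cite{ERW2}. Secondly, only the unit component of the classifying space is known to be an infinite loop space, and a round lens space need not belong to it. We therefore construct bundles whose individual fibres $S^3/C_r\times S^2$ lie in the unit component, while their total spaces have all the required eta invariants.

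Several other steps are adapted from earlier work: products with framed manifolds from \cite{BZ,XYZ}, the passage from one dimension to the next from \cite{BERW}, and the use of a thickened $2$-skeleton from \cite{ERW1}. Families over non-spherical bases have recently been used to produce rational homotopy classes of the same cobordism category by Li \cite{Li}, in work on Cayley plane bundles.

All our statements are rational. We define both $\inddiff$ and $\rho_k$ by means of total spaces of families, the former as in \cite{HSS}. We do not use the comparison with Hitchin's definition, for which see \cite{Eb} and \cite{ERW1}. The identification of $\rho_k$ with the class of Azzali's differential form is made here only for finite $\G$ (Remark \ref{form}).

\section{Families of psc metrics and the Stolz sequence}

Manifolds are spin and carry a reference map to $B\G$. Metrics are of product type near the boundary. ``Framed'' means stably framed. We write $A_\Q=A\otimes\Q$, and we use throughout that rational homology is rational framed bordism.

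\subsection{Index and rho invariants}
We use the exact sequence of Stolz \cite{St}
\[
\cdots\to\Omega_m(\G)\to R_m(\G)\xrightarrow{\ \partial\ }\Pos_{m-1}(\G)\to\Omega_{m-1}(\G)\to\cdots .
\]
Here $\Omega_m(\G)$ is the spin bordism group of $B\G$ and $\Pos_m(\G)$ is the bordism group of closed psc manifolds. The group $R_m(\G)$ is the bordism group of compact manifolds with a psc metric on the boundary.

Let $C^*\G$ be the maximal real group $C^*$-algebra. Statements for the reduced algebra follow by projecting. The index map $\alpha\colon R_m(\G)\to KO_m(C^*\G)$ is natural in $\G$ and multiplicative for products with closed manifolds \cite{PS3,XY,Ze}. For a closed manifold $u\colon P\to B\G$, it depends rationally only on $u_*(\hat A(P)\cap[P])\in H_*(\G;\Q)$. The Cheeger--Gromov invariant $\rho_{(2)}=\eta_{(2)}-\eta$ of the Dirac operator is a homomorphism $\Pos_m(\G)\to\R$, and it is unchanged under injective homomorphisms of groups \cite{PS2}.

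Let $F^q\G$ be the space of finitely supported complex functions $f$ on the elements of finite order of $\G$ such that $f(\gamma^{-1})=(-1)^qf(\gamma)$, with the conjugation action. Let $F^q_0\G$ be the subspace where $f(1)=0$. The delocalised Pontryagin character is an isomorphism
\begin{equation}\label{ph}
KO^\G_m(\underline E\G)\otimes\CC\;\cong\bigoplus_{p\equiv m\ (2)}H_p(\G;F^{(m-p)/2}\G),
\end{equation}
which is natural and compatible with products, see \cite{Ma} and \cite[\S2]{BZ}. We call $p$ the \emph{homological degree}, and we write $\mu$ for the assembly map to $KO_m(C^*\G)\otimes\CC$. The indices of closed manifolds come from the functions supported at $1\in\G$.

The groups in \eqref{ph} are built from the homology of centralisers of finite cyclic subgroups. Hence the image under $\mu$ of the summand of degree $p$ is spanned by the classes
\begin{equation}\label{gen}
\varphi_*\big(\beta\times\alpha[X]\big),\qquad \beta\in KO_{m-p}(\R C),
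\end{equation}
where $C$ is finite cyclic, $X$ is a closed connected framed $p$-manifold, and $\varphi\colon C\times\pi_1X\to\G$ is a homomorphism.

For $C$ finite cyclic and $m$ even, \eqref{ph} identifies $KO_m(\R C)\otimes\CC$ with $F^{m/2}C$ by taking characters. By the equivariant Atiyah--Patodi--Singer theorem \cite{Do}, the value of $\alpha[W]$ at $\zeta\neq1$ is $-\frac12\eta_\zeta$, where $\eta_\zeta$ is the equivariant eta invariant of the $C$-covering of $\partial W$.

\subsection{Inserting a concordance}
For psc metrics $G_0,G_1$ on a closed manifold $P$, put
\[
i(G_0,G_1)=[P\times[0,1],\,G_0\sqcup G_1]\in R_{\dim P+1}(\G).
\]
This class vanishes for isotopic metrics. It satisfies $i(G_0,G_1)+i(G_1,G_2)=i(G_0,G_2)$ and $\partial\, i(G_0,G_1)=[P,G_1]-[P,G_0]$.

Suppose that $(P,G)$ contains a cylinder $A=\Sigma\times[0,1]$ with metric $g+dt^2$, where $\Sigma$ is closed. Let $h$ be a psc metric on $A$ which equals $g+dt^2$ near both ends. We denote by $G[h]$ the result of replacing $G|_A$ by $h$. The length of the cylinder is immaterial, since collars can be stretched through psc metrics.

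\begin{lemma}\label{local}
The class $\iota(h):=i(G,G[h])$ depends only on $(\Sigma,g,h)$, and not on $(P,G)$. It is additive under concatenation of metrics on cylinders.
\end{lemma}

\begin{proof}
Let $U$ be obtained from $P\times[0,1]$ by removing the interior of $A\times[\frac13,\frac23]$ and rounding corners. It is a bordism from $P$ to $P\sqcup DA$, where $DA$ is the double. It can also be built from $\partial A\times(\text{hexagon})$, by attaching $A\times I$, $A\times I$ and $\overline{P\setminus A}\times I$ along three alternate sides $I$.

Give the hexagon a right-angled metric of product type near its sides, scaled up so that its product with $\partial A$ is psc. On the three attached pieces use the products of $I$ with $h$, $G|_A$ and $G$. This is a psc metric on $U$ with boundary values $G[h]$, $G$ and $G_D[h]$, where $G_D$ is the doubled cylinder metric. Do the same with $G|_A$ in place of $h$. With these two metrics on its ends, $U\times[0,1]$ is a bordism showing that
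\[
i(G,G[h])=i(G,G)+i(G_D,G_D[h])=i(G_D,G_D[h]).
\]
This proves the first claim. For the second, insert the two metrics one after the other in adjacent cylinders.
\end{proof}

\subsection{The index difference}
Let $E\to X$ be a bundle of closed manifolds over a compact base, with a vertical psc metric $g$. Choose a horizontal distribution and a metric $g_X$. By O'Neill's formula, the \emph{adiabatic metric} $g+\la^2g_X$ is psc for large $\la$. Its isotopy class does not depend on the choices. For $X$ closed and spin we write $[E]\in\Pos_*(\G)$ for its bordism class.

Let $k\geq1$. We represent elements of $\pi_k$ by smooth families over the torus $T^k$ which are equal to the base point outside a cube.

\begin{definition}
For a closed psc manifold $(M^n,g_0)$, define
\[
\Theta\colon\pi_k(\Rp(M),g_0)\to R_{n+k+1}(\G),\qquad
\Theta[g_b]=i(g_0+\la^2db^2,\;g_b+\la^2db^2),
\]
with $\la$ large, and put $\inddiff=\alpha\circ\Theta$.
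\end{definition}

Lemma \ref{local}, applied to $\Sigma=T^{k-1}\times M$, shows that $\Theta$ is a homomorphism. It is compatible with moving $g_0$ along a path.

For a closed psc manifold $(N^{n-1},g)$, consider the psc metrics on $N\times[0,1]$ which equal $g+dt^2$ near both ends. Let $\cG(N,g)$ be the path component of $g+dt^2$ in this space. It is an $H$-space under concatenation, so all its homotopy groups are abelian. Using $\Sigma=T^k\times N$ we define
\[
\Theta\colon\pi_k\cG(N,g)\to R_{n+k+1}(\G),\qquad \Theta[h_b]=\iota(h_b+\la^2db^2).
\]
If $(M,g_0)$ contains a cylinder on $(N,g)$, then insertion is a map $\cG(N,g)\to\Rp(M)$. It preserves $\Theta$ by Lemma \ref{local}.

\begin{lemma}\label{loop}
$\Theta\big(\pi_{k+1}(\Rp(N),g)\big)\subseteq\Theta\big(\pi_k\cG(N,g)\big)$.
\end{lemma}

\begin{proof}
Let $g_{b,s}$, with $(b,s)\in T^k\times S^1$, represent a class in $\pi_{k+1}(\Rp(N),g)$. The metric $g_{b,s}+\la^2ds^2+\la'^2db^2$ has scalar curvature $\scal(g_{b,s})+\mathcal O(\la^{-2})+\mathcal O(\la'^{-2})$. So it is psc for all $\la,\la'\geq\la_0$, and all these metrics are isotopic. Cut the circle open and regard $h_b=g_{b,s}+\la_0^2ds^2$ as a family in $\cG(N,g)$. Lemma \ref{local} then gives $\Theta[h_b]=\pm\Theta[g_{b,s}]$.
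\end{proof}

\section{The total space of a cocycle}\label{cut}

In this section $\G$ is finitely presented. We use the $6$-dimensional cobordism category $\cC$, the psc cobordism category $\cP$, and the component $B_0\cP$ of the empty manifold in the classifying space $B\cP$. These are recalled in Appendix \ref{app}.

\begin{definition}
Let $E\to X$ be a bundle of closed $5$-manifolds over a closed connected framed manifold. Suppose it has a vertical spin structure, a vertical psc metric and a map $E\to B\G$. We call it \emph{admissible} if
\begin{itemize}
\item its fibres, viewed as objects of $\cP$, lie in $B_0\cP$;
\item the fundamental class of $E$ goes to zero in $H_*(B\Spin(6)\times B\G;\Q)$ under the map given by $T(E/X)\oplus\R$ and the reference map.
\end{itemize}
A subspace $\mathcal A\subseteq R_m(\G)_\Q$ is \emph{large} if $\alpha(\mathcal A)$ contains the indices of all closed $m$-manifolds, and $\partial\mathcal A$ contains $[E]$ for every admissible bundle with $\dim E=m-1$.
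\end{definition}

\begin{theorem}\label{six}
Let $(N,g)\in B_0\cP$ be a closed connected psc $5$-manifold whose reference map induces $\pi_1N\cong\G$. Then, for every $k\geq1$, the group $\Theta(\pi_k\cG(N,g))$ spans a large subspace of $R_{k+7}(\G)_\Q$.
\end{theorem}

For the proof we map the homology sequence of $B\cP\to B\cC$ to the Stolz sequence.

\subsection{Cutting a cocycle}
Let $X$ be a compact framed $j$-manifold. Let $(U_i,M_i,a_i,W_{ii'})$ be a cocycle in $\cC$ over $X$, as in \S\ref{cocycles}. After shrinking the cover, there is $\ep>0$ such that all the morphisms have collars wider than $2\ep$.

Place $W_{ii'}$ over the interval $[a_i,a_{i'}]$ and the cylinder on $M_i$ over $(a_i-\ep,a_i+\ep)$. These pieces glue to a manifold $E$ with a proper map $(\pi,t)\colon E\to O$. Here $O\subseteq X\times\R$ is the open set whose slice over $x$ is the interval
\[
\big(\min_{U_i\ni x}a_i(x)-\ep,\ \max_{U_i\ni x}a_i(x)+\ep\big).
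\]
The map $\pi$ is a submersion, and its vertical tangent bundle comes with a structure map $E\to B\Spin(6)\times B\G$. Over the open set
\[
Z=\bigcup_i\{(x,t):x\in U_i,\ |t-a_i(x)|<\ep\}
\]
the map $(\pi,t)$ is a bundle of closed $5$-manifolds. If the cocycle lifts to $\cP$, the fibres of $\pi$ carry psc metrics $h$. Over $Z$ these have the form $g+dt^2$, with $g$ locally independent of $t$.

A \emph{cutting function} is a smooth function $f\colon X\times\R\to\R$ such that
\begin{itemize}
\item $f=\pm1$ for $\pm t$ large;
\item $\partial_tf$ has compact support in $Z$;
\item $0$ is a regular value.
\end{itemize}
The first two conditions hold for $\sum_i\psi_i(x)\sigma(t-a_i(x))$, where $(\psi_i)$ is a partition of unity and $\sigma$ increases from $-1$ to $1$ within $(-\frac\ep2,\frac\ep2)$. They are preserved by patching with partitions of unity on $X$. A generic perturbation $f+c(x)(1-f^2)$ achieves the third. So cutting functions exist, and they can be prescribed near $\partial X$. All data will be of product type there.

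Put $S=f^{-1}(0)$. This is a compact cooriented hypersurface in $O$. Away from $\supp\partial_tf$ it is locally a product $S'\times(\text{interval})$, with $S'$ a hypersurface in $X$. Hence $(\pi,t)$ is transverse to $S$: over $Z$ because $(\pi,t)$ is a submersion, and elsewhere because $\pi$ is one. Therefore
\[
E_S=(\pi,t)^{-1}(S)
\]
is a compact manifold of dimension $j+5$, with boundary lying over $\partial X$. Its tangent bundle is stably isomorphic to the vertical tangent bundle of $\pi$, so it is spin.

\subsection{The metric}
Assume that the cocycle lifts to $\cP$. Choose a smooth function $\chi\colon X\times\R\to[0,1]$ with compact support in $Z$, equal to $1$ near $\supp\partial_tf$. Choose a horizontal distribution $\cH$ for $\pi$ which lies in $\ker dt$ over a neighbourhood of $\supp\chi$. This is possible because the vertical part of $dt$ has no zeros over $Z$. Extend $h$ by zero on $\cH$, and for $\la\geq 1$ put
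\begin{equation}\label{metric}
h_\la=h+(\la^{2\chi}-1)\,dt^2,\qquad G_\la=h_\la+\la^2\pi^*g_X .
\end{equation}

\begin{lemma}\label{psc}
For all large $\la$, the restriction of $G_\la$ to $E_S$ is psc.
\end{lemma}

\begin{proof}
Write $S=K_1\cup K_2$ with $K_1,K_2$ compact, where $\chi=1$ near $K_1$ and $K_2$ is disjoint from $\supp\partial_tf$.

Near $K_1$ we have $G_\la=g+\la^2(dt^2+g_X)$. Its restriction to $E_S$ is an adiabatic metric for the bundle $E_S\to S$. So its scalar curvature tends to $\scal(g)>0$, uniformly over $K_1$.

Near a point of $K_2$ write $S=S'\times(\text{interval})$. Then $\pi\colon E_S\to(S',\la^2g_X)$ is locally a Riemannian submersion, with fibre metrics $h_\la$ and with horizontal distribution independent of $\la$. Over $Z$, on each fibre, $h_\la=g+\la^{2\chi}dt^2$ and $\chi$ depends only on $t$. Changing the variable $t$ shows that $\scal(h_\la)=\scal(h)$ everywhere. O'Neill's formula \cite[9.37]{Be} gives
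\[
\scal(G_\la|_{E_S})=\scal(h)+\la^{-2}\scal(g_X|_{S'})-|A|^2-|T|^2-|\nu|^2-2\check\delta\nu .
\]
Here $A$ is the integrability tensor, $T$ is the second fundamental form of the fibres, $\nu$ is their mean curvature vector, and $\check\delta$ is the horizontal divergence.

Let $\xi$ be the horizontal lift of a fixed vector field on $S'$. Since $\xi t=0$ near $\supp\chi$,
\[
\mathcal L_\xi h_\la=\mathcal L_\xi h+2(\xi\chi)(\log\la)\,\la^{2\chi}dt^2 .
\]
As $h_\la\geq h$, the vertical part of this has norm $\mathcal O(\log\la)$ with respect to $h_\la$. Unit horizontal vectors are $\la^{-1}$ times those of $G_1$. Hence $|T|$ and $|\nu|$ are $\mathcal O(\la^{-1}\log\la)$.

The fibre volume form of $h_\la$ is $\la^\chi$ times that of $h$. So the one-form dual to $\nu$ differs from its value at $\la=1$ by $\pm\log\la$ times the horizontal differential of $\chi$. This gives $\check\delta\nu=\mathcal O(\la^{-2}\log\la)$.

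Finally, near $\supp\chi$ the vertical part of a bracket $[\xi,\xi']$ lies in $\ker dt$. Its length is therefore independent of $\la$ everywhere, and $|A|=\mathcal O(\la^{-2})$. Altogether
\[
\scal(G_\la|_{E_S})=\scal(h)+\mathcal O(\la^{-2}\log^2\la),
\]
uniformly over the compact set $K_2$.
\end{proof}

\begin{proposition}\label{Phi}
The assignment of $E_S$ to a cocycle defines homomorphisms
\begin{gather*}
\Phi\colon H_j(B\cP;\Q)\to\Pos_{j+5}(\G)_\Q,\qquad
\Phi\colon H_j(B\cC;\Q)\to\Omega_{j+5}(\G)_\Q,\\
\Phi\colon H_j(B\cC,B\cP;\Q)\to R_{j+5}(\G)_\Q ,
\end{gather*}
which map the homology sequence of the pair to the Stolz sequence, up to signs. The fundamental class of $E_S$ defines a homomorphism
\[
\kappa\colon H_j(B\cC;\Q)\to H_{j+5}(B\Spin(6)\times B\G;\Q).
\]
For $j\geq2$, the composition of $\kappa$ with the Hurewicz map is an isomorphism on $\pi_j(B\cC,\emptyset)_\Q$.
\end{proposition}

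\begin{proof}
Represent a framed bordism class by a cocycle over $X$. In the relative case this is a cocycle in $\cC$ with a lift to $\cP$ over a collar of $\partial X$. Lemma \ref{psc} then provides a psc metric on $\partial E_S$.

A bordism between two representatives is again represented by a cocycle. The auxiliary data $f,\chi,\cH,g_X$ extend over it, as products near its faces. For large $\la$, the construction applied to this cocycle is a bordism of the required kind between the two results. Compatibility with the exact sequences is immediate from the definition.

The hypersurface $E_S$ separates the two ends of $E$. It is therefore homologous in $E$ to the level set in Theorem \ref{gmtw}, and that theorem gives the last assertion.
\end{proof}

We also write $\Phi$ and $\kappa$ for the compositions with Hurewicz maps and with the forgetful map. If a cocycle consists of a single bundle of objects $E_0\to X$, we may take $S=X\times\{0\}$. Then $\Phi$ is the class $[E_0]$ of the adiabatic metric, and $\kappa$ is the image of the fundamental class of $E_0$.

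\subsection{Two properties of $\Phi$}

\begin{lemma}\label{compare}
Let $(N,g)$ be as in Theorem \ref{six}. If $[h]\in\pi_k\cG(N,g)$ corresponds to $y\in\pi_{k+2}(B\cC,B\cP)$ under Theorem \ref{erw}, then $\Phi(y)=\pm\Theta[h]$ in $R_{k+7}(\G)_\Q$.
\end{lemma}

\begin{proof}
Cover $S^1$ by two arcs, each carrying the object $N$. On one component of their intersection put the morphism $N\times[0,1]$, and on the other the identity. Pull this cocycle back to $[0,1]\times T^k\times S^1$. Lift it to $\cP$ on the boundary, using $g+dt^2$ at $0$ and the family $h_b$, $b\in T^k$, at $1$.

In the notation of Theorem \ref{erw}, this defines a class in $H_{k+2}(B\mathcal T,B\mathcal Q;\Q)$. Its boundary is, up to sign, the Hurewicz image of the class in $\pi_{k+1}(B\mathcal Q)$ adjoint to $h$. Since $B\mathcal T$ is contractible, the boundary map is injective. So our cocycle represents the Hurewicz image of $\pm y$.

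Here $E=N\times O$. Take the product distribution for $\cH$ and a product metric on the base. Choose $\chi$ and $f=\psi_0\,\sigma(t-a_0)+\psi_1\,\sigma(t-a_1)$ to be pulled back from $S^1\times\R$, with $\psi_1$ monotone across each overlap. Then $S=[0,1]\times T^k\times\gamma$, where $\gamma\subset S^1\times\R$ is a circle. It runs once vertically through the morphism, at the point where $\psi_0=\psi_1$, and otherwise stays in $Z$.

Thus $E_S=[0,1]\times T^k\times N\times\gamma$. By \eqref{metric}, its two boundary metrics are a product metric $G$ and $G[h_b+\la^2db^2]$. Its class is therefore $\Theta[h]$.
\end{proof}

\begin{lemma}\label{spherical}
For $j\geq2$ and $z\in H_j(B_0\cP;\Q)$ there is $x\in\pi_j(B_0\cP)_\Q$ with $\Phi(x)=\Phi(z)$ and $\kappa(x)=\kappa(z)$.
\end{lemma}

\begin{proof}
The space $B_0\cP$ is a connected infinite loop space. By the Milnor--Moore theorem \cite[Appendix]{MM}, $z$ is the Hurewicz image of some $x$ plus a sum of Pontryagin products of classes of positive degree. It suffices to show that $\Phi$ and $\kappa$ vanish on such products.

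Both maps are additive for the sum of two maps $c,c'\colon X\to B\cP$. Indeed, $(c,c')$ lifts up to homotopy to $B\cP(2)$. It is thus represented by a cocycle which is split into two disjoint parts, representing $c$ and $c'$, whose union represents $c+c'$. If one cutting function is used for all three, the manifold $E_S$ of the union is the disjoint union of the other two.

A Pontryagin product is a combination of classes $[X_1\times X_2,\ c_1\mathrm{pr}_1+c_2\mathrm{pr}_2]$, with $X_1,X_2$ closed, framed and of positive dimension. Each map $c_i\mathrm{pr}_i$ factors through a manifold of lower dimension, so it represents zero in rational homology. Additivity now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{six}]
Let $m=k+7$ and let $\mathcal A$ be the span in question. By Theorem \ref{erw} and Lemma \ref{compare},
\[
\mathcal A=\Phi\big(\pi_{k+2}(B\cC,B\cP)_\Q\big),
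\]
where the base point lies in $B_0\cP$.

Let $a\in H_{m-4i}(\G;\Q)$ with $i\geq0$. The class $\hat A_i\in H^{4i}(B\Spin(6);\Q)$ is nonzero, since its restriction to $B\Spin(2)$ is nonzero. Pick a homology class $e$ with $\langle\hat A_i,e\rangle=1$. By Proposition \ref{Phi} there is $x\in\pi_{k+2}(B\cC)_\Q$ with $\kappa(x)=e\times a$. The closed class $\Phi(x)\in\Omega_m(\G)_\Q$ satisfies $u_*(\hat A\cap\Phi(x))=a$, and its image in $R_m(\G)_\Q$ lies in $\mathcal A$. Hence $\alpha(\mathcal A)$ contains the indices of all closed $m$-manifolds.

Now let $E\to X$ be admissible, with $\dim X=k+1$. It defines $z\in H_{k+1}(B_0\cP;\Q)$ with $\Phi(z)=[E]$ and $\kappa(z)=0$. Take $x$ as in Lemma \ref{spherical}. Since $\kappa(x)=0$, the image of $x$ in $\pi_{k+1}(B\cC)_\Q$ vanishes. So $x=\partial y$ for some $y\in\pi_{k+2}(B\cC,B\cP)_\Q$. Then $\Phi(y)\in\mathcal A$ and $\partial\Phi(y)=\pm[E]$.
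\end{proof}

\section{Bundles of lens spaces}

We now construct admissible bundles and compute their eta invariants.

Fix $\ell\geq0$ and $r\geq2$, and let $C_r\subset U(1)$ be the group of $r$-th roots of unity. Put
\[
Y=S^2\times B,\qquad B=S^2\times(S^2)^\ell .
\]
Let $v_0,v_1,x_1,\dots,x_\ell\in H^2(Y;\Z)$ be the generators of the factors, in this order. Put $w=v_0+v_1$ and $x=x_1+\dots+x_\ell$. Let $\xi$ and $\Lambda$ be Hermitian line bundles with $c_1(\xi)=w$ and $c_1(\Lambda)=x$.

\begin{definition}
Let $V=(\xi\oplus\xi^{-1})\otimes\Lambda$, and let $L_{r,\ell}=S(V)/C_r$ be the quotient of its sphere bundle by scalar multiplication. It has dimension $2\ell+7$ and a canonical map to $BC_r$.
\end{definition}

The structure group $SU(2)\times U(1)\to SO(4)$ of $V$ lifts to $\Spin(4)=SU(2)\times SU(2)$. So the disc bundle $D(V)$ is a spin $U(1)$-manifold. Moreover $L_{r,\ell}\to B$ is a bundle of closed $5$-manifolds with a vertical spin structure.

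Fix a unitary connection on $V$. Give $Y$ the metric $g_{S^2}+\la^2g_B$, with $\la\geq1$ and $g_{S^2}$ round. Give the fibres of $D(V)$ a rotationally symmetric psc metric which is cylindrical near the boundary, scaled by a factor $\delta$. For $\delta$ small, independently of $\la$, the resulting connection metric on $D(V)$ is psc by O'Neill's formula. It is $U(1)$-invariant. It induces a vertical psc metric on $L_{r,\ell}\to B$, together with an adiabatic metric on the total space.

\begin{lemma}\label{adm}
Let $X$ be a closed connected framed manifold and $\varphi\colon C_r\times\pi_1X\to\G$ a homomorphism. For small $\delta$, the bundle $L_{r,\ell}\times X\to B\times X$ is admissible.
\end{lemma}

\begin{proof}
The restriction of $V$ to $S^2\times\{b\}$ has $c_1=0$, so it is trivial as a Hermitian bundle. Hence the fibre is $Q\times S^2$, where $Q=S^3/C_r$. Deform the connection linearly to the trivial one. For small $\delta$ this is a path of psc metrics, ending at the product of round metrics.

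That product bounds $Q\times D^3$ with a torpedo metric on the disc, and this metric is right stable by Theorem \ref{stable}. The pair $(Q\times D^3,Q\times S^2)$ is $2$-connected, so the spin structure and the reference map extend. We obtain a morphism of $\cP$ from $\emptyset$ to $Q\times S^2$. Thus the fibres lie in $B_0\cP$.

The structure map of the total space factors through the product of $L_{r,\ell}\to B\Spin(6)\times BC_r$ and $X\to B\pi_1X$. The first factor kills the rational fundamental class, because $L_{r,\ell}$ has odd dimension and the target has no rational homology in odd degrees.
\end{proof}

\begin{lemma}\label{eta}
Let $\zeta=e^{2\pi iy}\neq1$ be an element of $C_r$. Then
\[
\eta_\zeta(S(V))=\pm\tfrac14(2\pi i)^{-\ell}\,e_\ell(y),\qquad
e_\ell(y):=\frac{d^\ell}{dy^\ell}\,\frac1{\sin^4\pi y},
\]
with a sign depending only on $\ell$.
\end{lemma}

\begin{proof}
The equivariant index of $D(V)$ is zero by the Lichnerowicz formula. The fixed set of $\zeta$ is $Y$, which has $\hat A(Y)=1$. Its normal bundle has Chern roots $x\pm w$. With $z=x+2\pi iy$, the index theorem of \cite{Do} gives
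\[
\tfrac12\eta_\zeta=\pm\int_Y\frac1{4\sinh\frac{z+w}2\,\sinh\frac{z-w}2}.
\]
Since $w^2=2v_0v_1$ and $w^3=0$, the denominator equals $2\cosh z-2\cosh w=4\sinh^2\frac z2-w^2$. So the integrand is
\[
\frac1{4\sinh^2(z/2)}+\frac{v_0v_1}{8\sinh^4(z/2)} .
\]
Only the second term contributes. Expand it in powers of $x$, and use $\int_{(S^2)^\ell}x^\ell=\ell!$ and $\sinh^4(\pi iy)=\sin^4\pi y$.
\end{proof}

\begin{proposition}\label{cyclic}
\textup{(i)} If $\ell$ is even, then $\rho_{(2)}(L_{r,\ell})\neq0$.

\textup{(ii)} Let $C$ be a finite cyclic group. Then $KO_{2\ell+8}(\R C)_\Q$ is spanned by the indices of classes $\omega\in R_{2\ell+8}(C)_\Q$ such that either $\partial\omega=0$, or $\partial\omega=\psi_*[L_{r,\ell}]$ for some injection $\psi\colon C_r\to C$.
\end{proposition}

\begin{proof}
We have $\csc^4=\frac16(\csc^2)''+\frac23\csc^2$. With the partial fraction expansion of $\csc^2$ this gives
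\begin{equation}\label{fractions}
e_\ell(y)=(-1)^\ell\sum_{j\in\Z}\Big(\frac{A_\ell}{(y+j)^{\ell+4}}+\frac{B_\ell}{(y+j)^{\ell+2}}\Big),\qquad A_\ell,B_\ell>0 .
\end{equation}
For even $\ell$ this is positive. Since $\rho_{(2)}(L_{r,\ell})=-\frac1r\sum_{\zeta\neq1}\eta_\zeta(S(V))$, part (i) follows from Lemma \ref{eta}.

Let $\tau$ be a Dirichlet character modulo $r$, not necessarily primitive, with $\tau(-1)=(-1)^\ell$. By \eqref{fractions},
\[
\sum_{a\in(\Z/r)^\times}\tau(a)\,e_\ell(a/r)=2(-1)^\ell\big(A_\ell\, r^{\ell+4}L(\ell+4,\tau)+B_\ell\, r^{\ell+2}L(\ell+2,\tau)\big).
\]
For $s\geq2$ we have $\operatorname{Re}L(s,\tau)\geq1-\sum_{j\geq2}j^{-2}>0$, so this sum is nonzero. By Fourier analysis on $(\Z/r)^\times$, the functions $a\mapsto e_\ell(ab/r)$, for $b\in(\Z/r)^\times$, span all functions of parity $(-1)^\ell$ on $(\Z/r)^\times$.

Since $\Omega_{2\ell+7}(C_r)_\Q=0$, there is $\omega_r\in R_{2\ell+8}(C_r)_\Q$ with $\partial\omega_r=[L_{r,\ell}]$. Let $r\geq2$ divide $|C|$, and let $\psi$ range over the injections $C_r\to C$. The characters $\alpha(\psi_*\omega_r)\in F^\ell C$ are induced from the subgroup of order $r$, so they are supported on it. By Lemma \ref{eta} and the previous paragraph, their restrictions to the elements of order exactly $r$ span all functions of parity $(-1)^\ell$ on these elements.

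It remains to consider functions supported at $1$. If $\ell$ is odd there are none in $F^\ell C$. If $\ell$ is even they are spanned by the index of a product of K3 surfaces. Induction on $r$ now shows that all of $F^\ell C$ is spanned. The classes used are rational, so they span over $\Q$ as well.
\end{proof}

\section{The image of the index difference}

From now on $M$ is a closed connected spin manifold of dimension $n\geq6$, with $\G=\pi_1M$ and $g_0\in\Rp(M)$.

\begin{theorem}\label{main}
Let $k\geq1$ and $m=n+k+1$. The span of the image of
\[
\inddiff\colon\pi_k(\Rp(M),g_0)\longrightarrow KO_m(C^*\G)\otimes\CC
\]
contains the indices of all closed spin $m$-manifolds over $B\G$, and it contains
\[
\mu\Big(\bigoplus_{\substack{p\leq n+k-7\\ p\equiv m\ (2)}}H_p\big(\G;F^{(m-p)/2}\G\big)\Big).
\]
\end{theorem}

We first extend Theorem \ref{six} to all dimensions and all base points.

\begin{proposition}\label{insert}
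After an isotopy of $g_0$, the manifold $(M,g_0)$ contains a cylinder on a closed psc hypersurface $(N,g)$ such that $\Theta(\pi_k\cG(N,g))$ spans a large subspace of $R_{n+k+1}(\G)_\Q$ for every $k\geq1$. In particular, $\Theta(\pi_k(\Rp(M),g_0))$ spans a large subspace.
\end{proposition}

\begin{proof}
Let $W\subset M$ be the union of the handles of index at most $2$ in a handle decomposition, and let $N=\partial W$. Then $W$ is connected and $\pi_1W\cong\G$. Dually, $W$ is built from $N$ by attaching handles of index at least $n-2\geq4$. So $(W,N)$ is $2$-connected, $N$ is connected, and $\pi_1N\cong\G$.

By Theorem \ref{stable} there is a right stable metric $h$ on $W$. Let $g$ be its boundary value. Right stability, applied to $\overline{M\setminus W}$, shows that $g_0$ is isotopic to a metric extending $h$. After stretching the collar, this metric contains a cylinder on $(N,g)$.

We argue by induction on $n$, for all $M$ and $g_0$ at once. If $n=6$, then $(W,h)$ is a morphism of $\cP$ from $\emptyset$ to $(N,g)$, and Theorem \ref{six} applies. If $n\geq7$, the inductive hypothesis applies to the closed manifold $(N,g)$. It shows that $\Theta(\pi_{k+1}(\Rp(N),g))$ spans a large subspace of $R_{n+k+1}(\G)_\Q$. We conclude by Lemma \ref{loop}.
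\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal A$ be the large subspace spanned by $\Theta(\pi_k\cG(N,g))$. The first assertion is part of the definition of largeness.

Consider a class \eqref{gen} with $p\leq m-8$ and $p\equiv m\bmod2$, and write $m-p=2\ell+8$. By Proposition \ref{cyclic} we may assume that $\beta=\alpha(\omega)$, where $\partial\omega$ is $0$ or $\psi_*[L_{r,\ell}]$. The class \eqref{gen} is then the index of
\[
\omega'=\varphi_*(\omega\times[X])\in R_m(\G)_\Q .
\]
By Lemma \ref{adm}, $\partial\omega'$ is either zero or the class of an admissible bundle. So $\partial\omega'=\partial a$ for some $a\in\mathcal A$. By exactness of the Stolz sequence, $\omega'-a$ comes from $\Omega_m(\G)_\Q$, and hence its index lies in $\alpha(\mathcal A)$. Therefore $\alpha(\omega')\in\alpha(\mathcal A)$.
\end{proof}

\begin{cor}\label{surj}
Suppose that $\G$ has rational homological dimension $q<\infty$, and that its reduced Baum--Connes assembly map is rationally surjective. Then the image of $\pi_k(\Rp(M),g_0)$ spans $KO_{n+k+1}(C^*_r\G)_\Q$ for all $k\geq\max(1,\,q-n+7)$. If $\G$ is finite, this holds for all $k\geq1$.
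\end{cor}

\begin{proof}
The summands of \eqref{ph} with $p>q$ vanish.
\end{proof}

\section{The $L^2$-rho class and the moduli space}

Let $\Diff_{x_0}(M)$ be the group of diffeomorphisms which fix a point $x_0$ and act as the identity on $T_{x_0}M$. It acts freely on $\Rp(M)$, and the projection to the \emph{observer moduli space} $\Mp_{x_0}(M)=\Rp(M)/\Diff_{x_0}(M)$ is a principal bundle \cite{BHSW}.

Let $\mathcal D\subseteq\Diff_{x_0}(M)$ be the open subgroup of finite index which preserves the isomorphism class of the spin structure. Then $\Mp_s(M)=\Rp(M)/\mathcal D$ is a finite covering of $\Mp_{x_0}(M)$. Each element of $\mathcal D$ has a unique lift to the spin structure which is the identity over $x_0$. So the tautological $M$-bundle over $\Mp_s(M)$ has a vertical spin structure, as well as a vertical psc metric.

Its total space maps to the Borel construction of the $\mathcal D$-space $M$, and hence to $B\Pi$, where $\Pi=\G\rtimes\pi_0\mathcal D$. On the fibres this map induces the inclusion $\G\subseteq\Pi$.

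\begin{definition}
The \emph{$L^2$-rho class} $\rho_k\in H^k(\Mp_s(M);\R)$ is defined by
\[
\langle\rho_k,c_*[X]\rangle=\rho_{(2)}[E_c].
\]
Here $X$ is a closed framed $k$-manifold, $c\colon X\to\Mp_s(M)$ is a map, and $[E_c]\in\Pos_{n+k}(\Pi)$ is the class of the pulled back bundle.
\end{definition}

This is well defined because the right-hand side is a bordism invariant of $(X,c)$. We also write $\rho_k$ for the pull-back to $\Rp(M)$. There the reference map factors through $B\G$, so $\Pi$ may be replaced by $\G$.

\begin{theorem}\label{rho}
Assume that $\G$ is not torsion-free, and let $k$ range over the positive integers with $n+k\equiv3\bmod4$.

\textup{(i)} Each $\rho_k$ is nonzero on $\pi_k(\Rp(M),g_0)$. The elements it detects have infinite order in $\pi_k(\Mp_{x_0}(M),[g_0])$.

\textup{(ii)} The classes $\rho_k$ generate a free graded-commutative subalgebra in the real cohomology of each path component of $\Rp(M)$, and of each path component of $\Mp_s(M)$.
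\end{theorem}

\begin{proof}
Choose an injection $\psi\colon C_r\to\G$ with $r\geq2$. Write $n+k=2\ell+7$, so that $\ell\geq0$ is even. By Proposition \ref{insert} and Lemma \ref{adm} there is $y_k\in\pi_k\cG(N,g)$ such that $\partial\Theta(y_k)$ is rationally a nonzero multiple of $\psi_*[L_{r,\ell}]$. A constant family over $T^k$ is zero in homology, so
\[
\langle\rho_k,y_k\rangle=\rho_{(2)}(\partial\Theta(y_k)).
\]
This is nonzero by Proposition \ref{cyclic}(i). Since $\rho_k$ comes from $\Mp_s(M)$, and a covering map is injective on homotopy groups, (i) follows.

For (ii), apply the additivity in Lemma \ref{local} to $\Sigma=X\times N$. It shows that the value of $\rho_k$ on a concatenation of maps $X\to\cG(N,g)$ is the sum of its values on these maps. Concatenating $y_{k_1},\dots,y_{k_s}$ gives a map
\[
S^{k_1}\times\dots\times S^{k_s}\to\cG(N,g)\to\Rp(M).
\]
Under it, $\rho_k$ therefore pulls back to $\langle\rho_k,y_k\rangle\sum_{k_i=k}u_i$, where $u_i$ is the generator of the $i$-th sphere. Consider finitely many distinct monomials in the $\rho_k$, with exponents at most $1$ if the degrees are odd. If each degree is repeated often enough among the $k_i$, their pull-backs are nonzero and involve disjoint sets of monomials in the $u_i$. So they are linearly independent.
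\end{proof}

The torsion hypothesis cannot be dropped. If $\G$ is torsion-free and satisfies the maximal Baum--Connes conjecture, then $\rho_{(2)}$ vanishes on $\Pos_*(\G)$ \cite{PS1}, and so all the $\rho_k$ vanish on $\Rp(M)$.

\begin{remark}\label{form}
Let $\G$ be finite. Then the $L^2$-rho form of \cite{Az} is $|\G|^{-1}$ times the Bismut--Cheeger eta form of the covering family, minus that of the family itself. Both families are invertible and have compact fibres, so the adiabatic limit formula of \cite{BC} applies to each. It shows that, on any smooth family in $\Rp(M)$, the class $\rho_k$ is the degree $k$ part of Azzali's class, up to a nonzero normalising constant. For $\G\neq1$ and $k$ as in Theorem \ref{rho}, her class thus distinguishes infinitely many concordance classes of vertical psc metrics on $M\times S^k\to S^k$, all of which restrict on every fibre to a metric isotopic to $g_0$.
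\end{remark}

\subsection{The action of diffeomorphisms}
The other classes of Theorem \ref{main} which come from torsion also survive in the moduli space.

\begin{proposition}\label{moduli}
Suppose that the maximal or the reduced assembly map of $\G$ is rationally injective. Let $k\geq1$ and $m=n+k+1$. Then the image of $\pi_k(\Rp(M),g_0)$ in $\pi_k(\Mp_{x_0}(M),[g_0])$ contains an abelian subgroup of rank at least
\[
\sum_{\substack{p\leq n+k-7\\ p\equiv m\ (2)}}\dim H_p\big(\G;F_0^{(m-p)/2}\G\big).
\]
\end{proposition}

\begin{proof}
An element which dies in the moduli space is represented by $\phi_b^*g_0$, for a family $\phi_b\in\Diff_{x_0}(M)$, $b\in T^k$, equal to the identity outside a cube. The bundle automorphism $(b,x)\mapsto(b,\phi_b(x))$ of $T^k\times M$ is the identity near one fibre, and it is the identity to first order along $T^k\times\{x_0\}$. These two subspaces generate the fundamental group. So the automorphism preserves the spin structure and the homotopy class of the reference map. It identifies our family with the constant one, and therefore $\partial\Theta=0$ on this element. In particular its index is that of a closed manifold.

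Consequently $\inddiff$, taken modulo the subspace $\mu(H_*(\G;\CC\cdot1))$, factors through the image of $\pi_k\cG(N,g)$ in $\pi_k(\Mp_{x_0}(M))$. This image is abelian. The classes in the proof of Theorem \ref{main} all come from $\pi_k\cG(N,g)$, so the bound follows from the injectivity of $\mu$.
\end{proof}

\begin{example}\label{thompson}
Let $\G=T\times\Z^3$, where $T$ is Thompson's group acting on the circle. It is finitely presented, so it is the fundamental group of closed psc spin manifolds of every dimension $n\geq6$. It satisfies the Baum--Connes conjecture \cite{Fa,HK}. As $T$ has elements of every finite order, $H_p(\G;F^0_0\G)$ is infinite dimensional for $p=0,1,2,3$. For each $m\geq8$, one of these $p$ satisfies $p\equiv m\bmod4$ and $p\leq m-8$. Hence, for any such $M$ and any $g_0$, the image of $\pi_k(\Rp(M))\to\pi_k(\Mp_{x_0}(M))$ contains an abelian group of infinite rank for every $k\geq1$.
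\end{example}

\subsection{Conjectures}
For $k=0$, the range obtained in \cite{XYZ} is $p\leq n-3$. Our range is four degrees shorter than its analogue, because the smallest bundle $L_{r,\ell}$ has dimension $7$ rather than $3$. The hypothesis $n\geq6$ is inherited from \cite{ERW1,ERW2}. We expect that both can be improved.

\begin{conjecture}
Theorem \ref{main} holds for all $p\leq n+k-3$.
\end{conjecture}

\begin{conjecture}
Theorem \ref{rho} holds for $n=5$.
\end{conjecture}

\appendix

\section{The psc cobordism category}\label{app}

We collect here the published results on cobordism categories that are used above.

\subsection{Right stable metrics}
Let $W\colon M_0\leadsto M_1$ be a cobordism, and let $\Rp(W)_{g_0,g_1}$ be the space of psc metrics on it with boundary values $g_0,g_1$. A metric $h$ in this space is \emph{right stable} if gluing with $h$ is a weak equivalence
\[
\Rp(W')_{g_1,g_2}\to\Rp(W\cup W')_{g_0,g_2}
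\]
for every cobordism $W'\colon M_1\leadsto M_2$ and every $g_2$. Right stable metrics form a union of path components, and cylinder metrics are right stable.

\begin{theorem}\label{stable}
\textup{(i) \cite{Ch,EF}} If $Q$ is a closed psc manifold, the product of its metric with a torpedo metric is right stable on $Q\times D^3\colon\emptyset\leadsto Q\times S^2$.

\textup{(ii) \cite[Theorem D]{ERW1}} If $\dim W\geq6$ and $(W,\partial W)$ is $2$-connected, then $W\colon\emptyset\leadsto\partial W$ has a right stable metric, for some psc boundary value.
\end{theorem}

\subsection{The categories}
Let $\G$ be finitely presented, and let $\theta\colon B\Spin(6)\times B\G\to BO(6)$ be the projection. The category $\cC$ has closed $5$-dimensional $\theta$-manifolds as objects. Its morphisms are collared $6$-dimensional $\theta$-cobordisms, embedded in $[0,a]\times\R^\infty$, where $a>0$ is called the length.

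The category $\cP$, denoted $\cP_\theta^{2,\mathrm{rst}}$ in \cite{ERW2}, has as objects those of $\cC$ equipped with a psc metric. Its morphisms are the cobordisms which are $2$-connected relative to the outgoing boundary, equipped with a right stable metric. Both categories are regarded as sheaves on smooth manifolds, by taking smooth families. Relative groups of $(B\cC,B\cP)$ refer to the mapping cylinder of the forgetful map.

Let $\cP(2)$ be the category of pairs of disjoint objects of $\cP$, and of pairs of disjoint morphisms of equal length. For an object $(N,g)$, let $\mathcal Q\subset\cP$ be the semigroup of its endomorphisms whose underlying cobordism is a cylinder. Let $\mathcal T\cong(0,\infty)$ be the image of $\mathcal Q$ in $\cC$. The space $B\mathcal T$ is contractible.

\begin{theorem}[Ebert--Randal-Williams]\label{erw}
\textup{(i)} The map $B\cP(2)\to B\cP\times B\cP$ is a weak equivalence. The resulting sum, given by disjoint union, makes $B_0\cP$ an infinite loop space.

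\textup{(ii)} Let $N$ be connected, with $\pi_1N\cong\G$. Regarding a metric on the cylinder as a loop in $B\mathcal Q$ gives, for $k\geq1$, an isomorphism
\[
\pi_k\cG(N,g)\to\pi_{k+1}(B\mathcal Q)\cong\pi_{k+2}(B\mathcal T,B\mathcal Q)\to\pi_{k+2}(B\cC,B\cP).
\]
\end{theorem}

Both statements are summarised in \cite[\S1.2]{ERW2}. Part (i) comes from the special $\Gamma$-space structure, in Segal's sense, on $B\cP$. Part (ii) combines Theorems C and D of that paper with the delooping of the space of stable concordances proved there, and with the surgery theorems for $\cC$ of \cite{GRW}.

\subsection{Cocycles}\label{cocycles}
A \emph{cocycle} over a compact manifold $X$, in one of the categories above, consists of a finite open cover $(U_i)$, families of objects $M_i$ over $U_i$, smooth functions $a_i\colon U_i\to\R$, and the following gluing data. On each component of $U_i\cap U_{i'}$, after possibly exchanging $i$ and $i'$, there is either a family of morphisms $W_{ii'}\colon M_i\leadsto M_{i'}$ of length $a_{i'}-a_i>0$, or an equality $(M_i,a_i)=(M_{i'},a_{i'})$. These data must be compatible with composition on triple intersections.

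Concordance classes of cocycles correspond to homotopy classes of maps from $X$ to the classifying space, also relative to a collar. This is \cite[Theorem 4.1.2]{MW}, applied after adjoining identities and subdividing the cover barycentrically. The functions $a_i$ are recovered from the lengths by a partition of unity.

\begin{theorem}[Galatius--Madsen--Tillmann--Weiss \cite{GMTW}]\label{gmtw}
There is a weak equivalence $B\cC\simeq\Omega^{\infty-1}MT\theta$. It sends a cocycle to the Pontryagin--Thom class of a regular level set of $t$ in the glued manifold $E$ of Section \ref{cut}, the slices of $O$ being identified with $\R$. Hence, by the Hurewicz and Thom isomorphisms, the fundamental class of this level set gives isomorphisms
\[
\pi_j(B\cC,\emptyset)_\Q\cong H_{j+5}(B\Spin(6)\times B\G;\Q),\qquad j\geq2 .
\]
\end{theorem}

\end{document}
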